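\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newcommand\RR{\mathbb{R}}
\newcommand\e{\varepsilon}
\newcommand\lam{\lambda}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\pa{\partial}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cV{\mathcal{V}}
\newcommand\cI{\mathcal{I}}
\newcommand\cA{\mathcal{A}}
\newcommand\cR{\mathcal{R}}
\newcommand\step[2]{\smallskip\noindent\textbf{step #1.} #2.}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Fast blow up for critical NLS]{Arbitrarily fast blow up by resonant pulses\\ for the mass critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

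\begin{document}
\begin{abstract}
For the focusing cubic Schr\"odinger equation in the plane, we construct one-bubble solutions whose mass is as close as we wish to that of the ground state $Q$, and which satisfy
$$\|\nabla u(t)\|_{L^2}\sim t^{\alpha}\ \text{ as } t\to+\infty,\qquad\text{or}\qquad \|\nabla u(t)\|_{L^2}\sim |t|^{-\nu}\ \text{ as } t\uparrow0,$$
for any given $\alpha>0$ or $\nu>2$. Stretched exponential rates occur as well. With a vortex in place of $Q$, the rate can be made to exceed any prescribed function, so the equation has no universal upper bound on the blow up rate. The fastest rates known before, $\log t$ and $|\log|t||/|t|$, were obtained by Martel and Rapha\"el with at least two bubbles. Here the bubble is fed with mass by a sequence of resonant high frequency pulses.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
We study how fast a solution of
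\begin{equation}\label{nls}
i\pa_tu+\Delta u+|u|^2u=0,\qquad (t,x)\in\RR\times\RR^2,
\end{equation}
can concentrate. The equation is locally well posed in $H^1$ and in $\Sigma=H^1\cap L^2(|x|^2dx)$, and a solution can cease to exist only if $\|\nabla u(t)\|_{L^2}\to\infty$, see \cite{Ca}. The flow conserves
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4 .
\]
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. Solutions with $M(u)<M(Q)$ are bounded in $H^1$ \cite{We} and scatter \cite{Do}. The pseudo-conformal transform
\begin{equation}\label{pc}
(\mathcal Cu)(t,x)=\frac1t\,e^{i\frac{|x|^2}{4t}}\,\bar u\Big(\frac1t,\frac xt\Big),\qquad t>0,
\end{equation}
is an involution on solutions which preserves the mass. It turns $e^{it}Q$ into a solution blowing up at the rate $1/|t|$. Up to symmetries, no other $H^1$ solution of mass $M(Q)$ blows up in finite time \cite{Me93}.

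\subsection{Single bubble blow up dynamics}
Suppose that
\begin{equation}\label{near}
\|u\|_{L^2}\le\|Q\|_{L^2}+\delta,\qquad 0<\delta\ll1 .
\end{equation}
Two blow up regimes are known in this range. One is the stable log--log regime \cite{Pe,MeRa05,MeRa06}. The other has the pseudo-conformal rate $(T-t)^{-1}$ \cite{BW,KS}. Rapha\"el \cite{Ra} proved that a finite time blow up solution which is not of log--log type satisfies $\|\nabla u(t)\|_{L^2}\gtrsim(T-t)^{-1}$. Kwak and Kwon \cite{KK} recently obtained lower bounds on the rate with no restriction on the mass.

Whether the pseudo-conformal rate can be exceeded under \eqref{near} is recorded in \cite{MR} as a long standing open problem, together with the related question of blow up in infinite time.

\subsection{Multi bubbles blow up dynamics}
Bubbles which concentrate at distinct points and interact weakly keep one of the two rates above \cite{Me90,Fan}. Martel and Rapha\"el \cite{MR} placed $K\ge2$ strongly interacting bubbles on a regular polygon. They obtained solutions of mass $KM(Q)$ with
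\begin{equation}\label{mr}
\|\nabla u(t)\|_{L^2}\sim\log t\ \text{ as }t\to+\infty,\qquad
\|\nabla v(t)\|_{L^2}\sim\frac{|\log|t||}{|t|}\ \text{ as }t\uparrow0 .
\end{equation}
Their method has since been adapted to other equations \cite{LY,Zh}. To our knowledge, the rates \eqref{mr} have remained the fastest known for \eqref{nls}, at any mass.

\subsection{Main results}
We write $g_\lam(x)=\lam^{-1}g(x/\lam)$.

\begin{theorem}[Infinite time blow up near the ground state]\label{th1}
Let $\delta>0$ and $\alpha>0$. There exist a solution $u\in C([0,+\infty),H^1)$ of \eqref{nls} satisfying \eqref{near}, and functions $\gamma(t)$ and $\lam(t)=(1+o(1))t^{-\alpha}$, such that
\begin{equation}\label{prof}
\lam(t)\big\|\nabla\big(u(t)-e^{i\gamma(t)}Q_{\lam(t)}\big)\big\|_{L^2}\to0\quad\text{as }t\to+\infty .
\end{equation}
In particular $\|\nabla u(t)\|_{L^2}=(1+o(1))\|\nabla Q\|_{L^2}\,t^\alpha$. If $\alpha>1$, then $u\in C([0,+\infty),\Sigma)$.

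Moreover, there is $\alpha_*>0$ such that, for $0<\alpha\le\alpha_*$, there is a solution $u\in C([0,+\infty),\Sigma)$ satisfying \eqref{near} and \eqref{prof} with $\log\|\nabla u(t)\|_{L^2}=(1+o(1))\,t^\alpha$.
\end{theorem}

\begin{corollary}[Finite time blow up near the ground state]\label{cor}
Let $\delta>0$ and $\nu>2$. There exist $T>0$, a solution $v\in C([-T,0),\Sigma)$ of \eqref{nls} satisfying \eqref{near}, $v^*\in L^2$, and functions $\gamma(t)$, $\lam(t)$ such that, as $t\uparrow0$,
\[
v(t)-e^{i\gamma(t)}Q_{\lam(t)}\to v^*\ \text{ in }L^2,\qquad
\|\nabla v(t)\|_{L^2}=(1+o(1))\frac{\|\nabla Q\|_{L^2}}{\lam(t)},\qquad \lam(t)=(1+o(1))|t|^{\nu}.
\]
For $0<\alpha\le\alpha_*$, the same holds with $|\log\lam(t)|=(1+o(1))|t|^{-\alpha}$ in place of the power law.
\end{corollary}

\begin{theorem}[No universal upper bound]\label{th3}
There is a constant $M_*$ with the following property. For every nondecreasing $g:[1,\infty)\to[1,\infty)$, there exist solutions $u\in C([0,+\infty),\Sigma)$ and $v\in C([-T,0),\Sigma)$ of \eqref{nls}, of mass at most $M_*$, such that
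\[
\|\nabla u(t)\|_{L^2}\ge g(t)\ \text{ for all large }t,\qquad
\|\nabla v(t)\|_{L^2}\ge g(1/|t|)\ \text{ for all small }|t| .
\]
\end{theorem}

\noindent{\it Comments on the main results.}

\medskip
\noindent{\it 1. The mechanism.} Here is the heuristic picture. A bubble whose mass is below $M(Q)$ by a constant times $b^2$ obeys $\lam^3\ddot\lam=b^2$. Fast blow up requires this deficit to be filled gradually as $\lam\to0$. We send onto the bubble three wave packets of $L^2$ size $\e$, whose frequencies form a rectangle with the origin. They exchange with it a mass of order roughly $\e^3$, so $\e\approx b^{2/3}$ is enough. The energy of the packets is then about $\e^2/\lam^2\approx\ddot\lam^{2/3}$. Thus faster blow up costs less energy, and for $\lam=|t|^\nu$ the total cost is finite when $\nu>2$.

\medskip
\noindent{\it 2. Related ideas.} Rates driven by a tail or by a prescribed radiation are known for other equations, see \cite{MMR,JLR}. Resonant rectangles are used for energy transfer in \cite{CKSTT}, and for the creation of the zero mode in \cite{CDS}. A radiation which is flat at the singular point appears in \cite{BW}. The construction by backwards solutions and compactness goes back to \cite{Me90}. Mixed energy--virial functionals are used in \cite{RS}, and the role of the mass parameter in the law of $\lam$ is also central in \cite{MR}. The new ingredients are the use of resonant pulses to steer the mass of a bubble, and the control of the bubble by conservation laws alone between two pulses.

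\medskip
\noindent{\it 3. Radiation.} The solutions of \cite{MR} are pure multi-bubbles. Ours carry a small radiation, which by \cite{Me93} cannot be avoided in Corollary~\ref{cor}. We claim no regularity beyond $H^1$ or $\Sigma$.

\medskip
\noindent{\it 4. What remains open.} The bubble in Theorem~\ref{th3} is a vortex, whose mass is not close to $M(Q)$. We do not know whether arbitrary rates occur under \eqref{near}. The obstacle is that pulses which have already left the bubble must be negligible at the origin at all later times. A symmetry guarantees this for a vortex, while for $Q$ we only have a Gevrey type estimate. The finite time rates $|t|^{-\nu}$ with $1<\nu\le2$ also remain open in $H^1$.

\subsection{Notation}
We set $f(u)=|u|^2u$, $\la g,h\ra=\re\int g\bar h$ and $J=x+2it\nabla$. We write $a\simeq b$ when $a\lesssim b\lesssim a$. One has
$\|\nabla\mathcal Cu(1/t)\|_{L^2}=\frac12\|Ju(t)\|_{L^2}$.

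We use the Strichartz estimates and the following standard facts \cite{Ca}. The $H^1$ flow preserves $\Sigma$ and the Schwartz class, and it is continuous in $\Sigma$. On compact time intervals, solutions bounded in $H^1$ depend on their data in a Lipschitz way for the $L^2$ norm. If $\|z(0)\|_{L^2}$ is small, then the solution $z$ is global, $\|z\|_{L^4_{t,x}}\lesssim\|z(0)\|_{L^2}$, and for all $t$
\begin{equation}\label{small}
\|z(t)\|_{H^s}\lesssim\|z(0)\|_{H^s}\ \ (s=\tfrac12,1),\qquad
\|J^\beta z(t)\|_{L^2}\lesssim_\beta\|(1+|x|)^{|\beta|}z(0)\|_{L^2}.
\end{equation}

\subsection{Outline of the paper}
In the proofs the singular time is $t=0$, and we solve the equation for $t>0$, away from it. Section~\ref{s2} introduces the bubble, its reference scale and the radiation. Section~\ref{s3} proves uniform estimates for solutions with finitely many pulses. Section~\ref{s4} passes to the limit and chooses the rates.

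\section{Approximate solution}\label{s2}

\subsection{The profile}
Let $m=0$ or $m=2400$. The second value is not optimized. Among $H^1$ functions of the form $g(r)e^{im\vartheta}$, the quotient $\|\nabla \cdot\|_{L^2}^2\|\cdot\|_{L^2}^2/\|\cdot\|_{L^4}^4$ attains its infimum. This follows from Weinstein's argument \cite{We}, since these functions embed compactly in $L^4$; see also \cite{SZ}. After normalization, a minimizer is a Schwartz function
\[
W=q(r)e^{im\vartheta},\quad q>0\ \text{ for }r>0,\qquad \Delta W-W+f(W)=0,\qquad E(W)=0,
\]
and $E\ge0$ on all functions of this form with mass $M(W)$. For $m=0$ we have $W=Q$.

Fix an odd integer $K\ge2m+3$ with $(K-m)^2\ge6\sup r^2q^2$. Identify $\RR^2$ with $\mathbb C$ and set
\[
(\cR g)(y)=e^{-2\pi im/K}g(e^{2\pi i/K}y).
\]
We call $g$ \emph{invariant} if $\cR g=g$. The profile $W$ is invariant, and the flow preserves invariance. The angular modes of an invariant function lie in $m+K\mathbb Z$. Hence a smooth invariant function vanishes at the origin to order at least $m$. Let
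\[
B(\eta)=\|\nabla\eta\|_{L^2}^2+\|\eta\|_{L^2}^2-\la2|W|^2\eta+W^2\bar\eta,\eta\ra .
\]

\begin{lemma}[Coercivity]\label{coer}
There are $c,C>0$ such that every invariant $\eta\in H^1$ with $\la\eta,iW\ra=\la\eta,|y|^2W\ra=0$ satisfies
$B(\eta)\ge c\|\eta\|_{H^1}^2-C\la\eta,W\ra^2$.
\end{lemma}

For $m=0$ this is classical. For $m>0$, the proof uses a Pohozaev multiplier of the kind found in the uniqueness and nondegeneracy theory of \cite{Mi,SW}.

\begin{proof}
\step1{Reduction} Write $\eta=(g_1+ig_2)(r)e^{im\vartheta}+\eta_\perp$, where $\eta_\perp$ has modes $m+jK$, $j\neq0$. On $L^2(rdr)$, let
\[
L_+=-\pa_r^2-r^{-1}\pa_r+m^2r^{-2}+1-3q^2,\qquad L_-=L_++2q^2 .
\]
Then $B(\eta)=\la L_+g_1,g_1\ra+\la L_-g_2,g_2\ra+B(\eta_\perp)$, and $B(\eta_\perp)\ge\frac12\|\eta_\perp\|_{H^1}^2$ by the choice of $K$. We have
\[
L_-q=0,\qquad L_+q=-2q^3,\qquad L_+(q+rq')=-2q .
\]
Since $q>0$, $L_-$ is nonnegative with kernel $\RR q$. By minimality, $L_+\ge0$ on $q^\perp$.

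Assume that $\ker L_+=\{0\}$. If $g\perp q$ and $\la L_+g,g\ra=0$, then $L_+g\in\RR q$, so $g\in\RR(q+rq')$. This function is not orthogonal to $r^2q$. Hence $L_+$ is positive definite on $\{q,r^2q\}^\perp$. The essential spectrum of $L_\pm$ is $[1,\infty)$, and the lemma follows.

\step2{The kernel of $L_+$ is trivial} For $m=0$ this is due to Kwong \cite{Kw}. Let $m>0$ and let $\phi\ne0$ solve $L_+\phi=0$. As $L_+$ has exactly one negative eigenvalue, $\phi$ changes sign exactly once, say from positive to negative. Also $\int\phi q^3rdr=0$. From $L_-\phi=2q^2\phi$ we get
\[
rq^2(\phi/q)'=-2\int_0^r\phi q^3r'dr'<0 ,
\]
so $\phi/q$ is decreasing. A direct computation gives, for $h=r^{1/3}q'+\frac13r^{-2/3}q$,
\[
L_+h=\varpi q,\qquad \varpi=\Big(\frac43m^2-\frac4{27}\Big)r^{-8/3}-\frac23r^{-2/3}.
\]
Since $q$ and $\phi$ vanish like $r^m$ at $0$, there are no boundary terms in the identities
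\[
\int\varpi q\phi\,rdr=0,\qquad \int\varpi q^2rdr=-2\int hq^3rdr=0 .
\]
The function $\varpi$ changes sign once, from positive to negative, at some $r_*$. Therefore
\[
0=\int\Big(\frac\phi q(r)-\frac\phi q(r_*)\Big)\varpi q^2\,rdr>0,
\]
a contradiction.
\end{proof}

\subsection{The reference scale}
A positive function $\omega$, defined for small $l>0$, is \emph{admissible with exponent $\nu>1$} if
\[
\omega\text{ is nonincreasing},\qquad l^{1/\nu}\omega(l)\text{ is nondecreasing},\qquad \int_0\frac{dl}{l\omega(l)}<\infty,
\]
and if either $\nu=4$ or $\omega(l)=c\,l^{-1/\nu}$. Fix such an $\omega$. For large $n$, let
\[
\lam_n=e^{-\sqrt n},\qquad b_n=\lam_n^2\,\omega(\lam_n),\qquad \sigma(l)=b_n^2\ \text{ for }\lam_n\le l<\lam_{n-1}.
\]
Then $b_n/\lam_n$ decreases and $b_n/\lam_n^2$ is nondecreasing. Hence $b_n$ decreases, $b_{n+1}/b_n\to1$, and $\sigma(l)=(1+o(1))l^4\omega(l)^2$. Let $\lam(t)$ be the increasing solution of
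\begin{equation}\label{ode}
\dot\lam^2=2\int_0^\lam\sigma(l)\,l^{-3}dl,\qquad \lam(0)=0 .
\end{equation}
The monotonicity assumptions give $\dot\lam\simeq\lam\omega(\lam)$, so $\lam$ exists and
$t\simeq\int_0^{\lam(t)}dl/(l\omega(l))$. It is $C^1$ and convex, and $t/\lam(t)$ increases to infinity as $t\downarrow0$.

Define $t_n$ by $\lam(t_n)=\lam_n$, and let $I_n=[t_n,t_{n-1}]$. On $I_n$,
\begin{equation}\label{scale}
\lam^3\ddot\lam=b_n^2,\qquad \lam=(1+o(1))\lam_n,\qquad \lam\dot\lam\simeq b_n,\qquad |I_n|\simeq\frac{\lam_n^2}{b_n\sqrt n}\gg\lam_n^2 .
\end{equation}
Moreover,
\begin{equation}\label{bl}
\lam_n^2\lesssim b_n\lesssim\lam_n^{2-1/\nu}\le\lam_n,\qquad t_nb_n^{2/3}\lesssim\lam_n^{7/6}.
\end{equation}
The last bound follows from the first one when $\nu=4$, and from $t_n\simeq\lam_n^{1/\nu}$ when $\omega$ is a power.

\subsection{Pulses and their interaction with the bubble}
Fix $0<\theta\le10^{-3}$. If $\nu>2$, we also require $3\theta<\frac13-\frac2{3\nu}$. Let
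\[
N_k=\lam_k^{-\theta},\quad \kappa_k=\frac{N_k}{\lam_k},\quad \e_k=(N_kb_k^2)^{1/3},\quad \tau_k=t_k+\lam_k^2,\quad \rho_k(t)=\lam_k+\frac{|t-\tau_k|}{\lam_k}.
\]
By \eqref{bl},
\begin{equation}\label{eps}
\e_k\lesssim\lam_k^{2/3-\theta},\qquad \e_k(\e_k+\lam_k)\lesssim b_k\lam_k^{1/3-\theta},\qquad \e_kt_k\lesssim\lam_k^{7/6-\theta}.
\end{equation}
Note that $\sum_k\lam_k^c<\infty$ for every $c>0$.

Let $\xi_1=(3,0)$, $\xi_2=(0,4)$ and $\xi_3=\xi_1+\xi_2$. Let $\Omega$ be the set of their images under the rotations of angle $2\pi j/K$. For a real Schwartz function $A$, put
\[
\cI(\gamma,\ell)=e^{-i(\gamma+\ell^{-2})}\int_\RR\int_{\RR^2}\overline{W_\ell(y)}\,\prod_{i=1}^3A(y-2\tau\xi_i)\,dy\,d\tau .
\]
If $A\ge0$ is a narrow bump at a point where $W\neq0$, then $\cI(0,1)\ne0$. By density, we can fix $A$ with $\hat A\in C_c^\infty$ and $\cI(0,1)\neq0$. There is then $\ell_0\le\frac18$ such that $|\cI(\gamma,\ell)|\gtrsim1$ for $|\ell-1|\le\ell_0$.

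Given $\zeta_k\in\mathbb C$ with $|\zeta_k|\le1$, the \emph{incoming pulse} is the invariant free wave
\[
p_k^-(t)=\e_k\,e^{i(t-\tau_k)\Delta}(g_k)_{\lam_k},\qquad
g_k=\sum_{j=0}^{K-1}\cR^j\Big[A(y)\big(e^{iN_k\xi_1\cdot y}+e^{iN_k\xi_2\cdot y}+\zeta_ke^{iN_k\xi_3\cdot y}\big)\Big].
\]
We say that $p$ obeys the \emph{pulse bounds} of index $k$ if, for all $j$ and $L$,
\begin{equation}\label{pulse}
|\nabla^jp(t,x)|\lesssim_{j,L}\frac{\e_k\kappa_k^j}{\rho_k(t)}\sum_{\xi\in\Omega}\Big(1+\frac{|x-2\kappa_k(t-\tau_k)\xi|}{\rho_k(t)}\Big)^{-L}.
\end{equation}
They hold for $p_k^-$ by Galilean invariance and the decay of free Schwartz waves. They also hold if the amplitudes in $g_k$ are replaced by any bounded family of Schwartz functions.

The pulse meets the bubble during the \emph{window} $S_k=[t_k,t_k+2\lam_k^2]$. In the next lemma we drop the index $k$ and use the variables $s=(t-\tau_k)/\lam_k^2\in[-1,1]$ and $y=x/\lam_k$, with the $L^2$ invariant scaling. For $\gamma\in\RR$ and $\ell\in[\frac12,2]$, let
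\[
P=e^{i\gamma+i(s+1)/\ell^2}W_\ell,\qquad \cV g=2|P|^2g+P^2\bar g,\qquad \mathcal Q(g)=2P|g|^2+\bar Pg^2 .
\]
Thus $P$ solves \eqref{nls}, and $f(P+g)=f(P)+\cV g+\mathcal Q(g)+f(g)$.

\begin{lemma}[Crossing of a pulse]\label{cross}
There exist smooth invariant functions $p,\tilde p$ on $[-1,1]\times\RR^2$, depending continuously on $(\zeta,e^{i\gamma},\ell)$, with the following properties, uniformly in these parameters and in $k$.
\begin{itemize}
\item[(i)] $N(p-p^-)$ and $N(\tilde p-ip^-)$ obey the pulse bounds.
\item[(ii)] Near $s=-1$, $p=p^-$. Near $s=1$, $p$ equals a free wave $p^+$ which obeys the pulse bounds for all times. Near both ends, $\tilde p=ip$.
\item[(iii)] $(i\pa_s+\Delta+\cV)p$ and $(i\pa_s+\Delta+\cV)\tilde p$ are $O(\lam_k^{10})$ in $\Sigma$.
\item[(iv)] $\displaystyle\int_{-1}^1\la\mathcal Q(p),\tilde p\ra\,ds=-2Kb^2\im\big(\bar\zeta\,\cI(\gamma,\ell)\big)+O(b^2/N)$.
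\end{itemize}
\end{lemma}

\begin{proof}
\step1{Construction} Fix $\chi_0\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. Fix $\xi\in\Omega$ and let $\phi_\xi=N\xi\cdot y-N^2|\xi|^2s$. Let $\cA$ be the class of families $a(s,y)$ such that, for all $j,\beta,L$,
\[
|(N^{-1}\pa_s)^j\pa_y^\beta a|\lesssim(1+|y-2Ns\xi|)^{-L}.
\]
Let $\cA_0\subset\cA$ consist of those supported in $\{s\in\operatorname{supp}\chi_0\}$ which satisfy the same bounds with the weight $(1+|Ns|+|y|)^{-L}$. Multiplication by $\chi_0P^2$, $\chi_0\bar P^2$ or $\chi_0|P|^2$ maps $\cA$ to $\cA_0$. We have $p^-=\e\sum_\xi e^{i\phi_\xi}a_\xi^-$ with $a_\xi^-\in\cA$.

The function $e^{i\phi_\xi}a+e^{-i\phi_\xi}\bar c$ is annihilated by $i\pa_s+\Delta+\chi_0\cV$ provided that
\begin{equation}\label{sys}
\begin{aligned}
(i\pa_s+2iN\xi\cdot\nabla+\Delta)a&=-\chi_0(2|P|^2a+P^2c),\\
2N^2|\xi|^2c&=(-i\pa_s+2iN\xi\cdot\nabla+\Delta+2\chi_0|P|^2)c+\chi_0\bar P^2a .
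\end{aligned}
\end{equation}
Integrate the first equation from $s=-1$, and divide the second by $2N^2|\xi|^2$. The system becomes $(a,c)=(a_\xi^-,0)+\mathcal T(a,c)$, where $\mathcal T$ is \emph{complex} linear.

The map $\mathcal T$ sends $\cA\times\cA_0$ to $N^{-1}(\cA\times\cA_0)$. This is clear for the second component. For the first, pass to the frame $y-2Ns\xi$. There $e^{is\Delta}$ is bounded on the Schwartz class, and each Schwartz seminorm of a source in $\cA_0$ has time integral $O(1/N)$. Time derivatives are read from the equation.

Let $(a_\xi,c_\xi)=\sum_{j\le L}\mathcal T^j(a_\xi^-,0)$ with $L=\lceil20/\theta\rceil$. This pair solves \eqref{sys} up to an error in $N^{1-L}\cA$. Set
\[
p=\e\sum_\xi\big(e^{i\phi_\xi}a_\xi+e^{-i\phi_\xi}\bar c_\xi\big),\qquad
\tilde p=\e\sum_\xi\big(e^{i\phi_\xi}ia_\xi+e^{-i\phi_\xi}\overline{ic_\xi}\big).
\]
The construction commutes with $\cR$, and (i) and (ii) are immediate. Since $(1-\chi_0)\cV p$ and $(1-\chi_0)\cV\tilde p$ are smaller than any power of $1/N$, (iii) holds.

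\step2{The resonant integral} By (i), replacing $(p,\tilde p)$ by $(p^-,ip^-)$ in (iv) costs $O(\e^3N^{-2})=O(b^2/N)$. Next,
\[
\la\mathcal Q(p^-),ip^-\ra=-\im\int\bar Pf(p^-)\,dy .
\]
The time integral of $\int\bar Pf(p^-)dy$ is a sum of terms
\[
\e^3\iint e^{i(\phi_\xi+\phi_{\xi'}-\phi_{\xi''})}\,\bar P\,a^-_\xi a^-_{\xi'}\overline{a^-_{\xi''}}\,dy\,ds .
\]
One integration by parts, in $y$ or in $s$, shows that such a term is $O(\e^3N^{-2})$ unless $\xi+\xi'=\xi''$ and $|\xi|^2+|\xi'|^2=|\xi''|^2$. In that case $\xi\perp\xi'$ and $\{|\xi|,|\xi'|\}=\{3,4\}$. As $K$ is odd, the triple is a rotation of $(\xi_1,\xi_2,\xi_3)$ or of $(\xi_2,\xi_1,\xi_3)$. By invariance, these $2K$ triples contribute equally.

Finally, set $\tau=Ns$. Replace $P(s)$ by $P(0)$ and $e^{is\Delta}A$ by $A$, with errors $O(|s|)$. Each triple then gives $\e^3N^{-1}\big(\bar\zeta\,\cI(\gamma,\ell)+O(1/N)\big)$, and $\e^3/N=b^2$.
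\end{proof}

\subsection{The background radiation}
We use the pulses $n_0\le k\le n_1$, and all other pulses are set to zero. From now on, implicit constants are independent of $n_0$, $n_1$, the indices, the time and the $\zeta_k$. The integer $n_0$ is chosen last and is large.

Long before its window, a pulse has to be part of an exact solution. Fix a radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, with $\|\pa^\beta\chi\|_{L^\infty}\le C^{|\beta|+1}(\beta!)^2$. Let
\[
R_k=\kappa_kt_k,\qquad p_k^*=\big(1-\chi(x/R_k)\big)p_k^-(0).
\]
The sequence $R_k$ increases to infinity. Let $z_k$ be the invariant solution of \eqref{nls} with $z_k(0)=\sum_{j\le k}p_j^*$, and let
\[
d_k=z_k-z_{k-1}-p_k^- .
\]

\begin{lemma}[Estimates on the background]\label{back}
For $0\le t\le1$ we have $\|z_k\|_{H^{1/2}}\lesssim1$, $\|\nabla^jz_k\|_{L^2}\lesssim_j\kappa_k^j$, and
\begin{equation}\label{dk}
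\|\nabla^jd_k\|_{L^2}\lesssim\e_k\lam_k^{1-\theta}\kappa_k^j\qquad(0\le j\le3).
\end{equation}
There is $c_1>0$, depending only on $\chi$, such that for $0<t\le t_k$
\begin{equation}\label{flat}
\|xd_k\|_{L^2}\lesssim\lam_k^{7/6-3\theta},\qquad
\|z_k-z_{k-1}\|_{L^2(|x|\le2)}\lesssim\lam_k^{c_1\sqrt{t_k/t}} .
\end{equation}
\end{lemma}

\begin{proof}
\step1{Regularity} By \eqref{eps}, $\sum_{j\ge n_0}\e_j\kappa_j^{1/2}$ is small. So \eqref{small} applies and gives the $H^{1/2}$ bound. Let
\[
\|g\|_{[a]}=\sum_\beta\frac{a^{|\beta|}}{(\beta!)^2}\|\pa^\beta g\|_{L^2},\qquad a_k=\frac k{400\kappa_k}.
\]
The Fourier support of $p_k^-$ lies in $|\xi|\le6\kappa_k$, and the cutoff is a bounded multiplier for $\|\cdot\|_{[a_k]}$. Hence
\[
\|p_k^*\|_{[a_k]}\lesssim\e_ke^{10\sqrt{a_k\kappa_k}}=\e_k\lam_k^{-1/2}.
\]
This is summable and $a_k$ decreases, so $\|z_k(0)\|_{[a_k]}$ is small.

Consider the analogous norms built on $L^4_{t,x}$ and $L^{4/3}_{t,x}$. By the Leibniz rule, they satisfy the trilinear H\"older inequality with constant $1$. The usual small data contraction therefore runs in these norms, uniformly in $a$. It gives
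\begin{equation}\label{gev}
\|z_k(t)\|_{[a_k]}+\|z_{k-1}(t)\|_{[a_k]}\le1 .
\end{equation}
In particular $\|\nabla^jz_k\|_{L^2}\lesssim_j\kappa_k^j$.

\step2{Estimates on $d_k$} At $t=0$ the centers in \eqref{pulse} lie outside the ball of radius $6R_k$, and $\rho_k(0)\lesssim R_k/N_k$. Thus $\|d_k(0)\|_{L^2}\lesssim\lam_k^{10}$. Moreover,
\[
|(i\pa_t+\Delta)d_k|\lesssim(|z_k|^2+|z_{k-1}|^2)(|d_k|+|p_k^-|).
\]
We put the term with $d_k$ in $L^{4/3}_{t,x}$ and absorb it. We put the other in $L^1_tL^2_x$, using $H^{1/2}\subset L^4$. This yields
\[
\|d_k\|_{L^\infty L^2}\lesssim\lam_k^{10}+\|p_k^-\|_{L^1L^\infty}\lesssim\e_k\lam_k\sqrt k .
\]
Interpolation with $\|\nabla^Ld_k\|_{L^2}\lesssim\kappa_k^L$, for large $L$, gives \eqref{dk}. By \eqref{small} we also have $\|J^\beta d_k\|_{L^2}\lesssim R_k^{|\beta|}$, and the same interpolation gives $\|Jd_k\|_{L^2}\lesssim\e_k\lam_k^{1-\theta}R_k$. Since $x=J-2it\nabla$, the first bound in \eqref{flat} follows from \eqref{eps}.

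By \eqref{dk} and Sobolev's inequality,
\begin{equation}\label{dinf}
\|d_k\|_{L^q}+\kappa_k^{-1}\|\nabla d_k\|_{L^q}\lesssim\e_k\lam_k^{-2\theta}\qquad(q=4,\infty).
\end{equation}
Since $\int\rho_j^{-2}dt\le2$ and $z_k=\sum_{j\le k}(p_j^-+d_j)$, we get $\|z_k\|_{L^2([0,1],L^\infty)}\lesssim1$.

\step3{Smallness near the origin} Fix $t\le t_k$, and write $D=z_k-z_{k-1}$, $R=R_k$, $a=a_k$. For a constant $C_1$ to be chosen, let
\[
H=\frac R{C_1t},\qquad \Gamma=\frac12\sqrt{aH}=\frac{\sqrt k}{40\sqrt{C_1}}\sqrt{\frac{t_k}t},\qquad \varphi(x)=\Gamma\,(1-|x|/R)_+ ,
\]
and let $\Pi=\chi(-i\nabla/H)$. Using \eqref{gev} with $\lfloor\Gamma\rfloor$ derivatives, we find $\|\nabla(1-\Pi)D\|_{L^2}\lesssim He^{-\Gamma}$.

The kernel of $\nabla\Pi$ is bounded by $CH^3e^{-c\sqrt{H|x|}}$. Also $|\varphi(x)-\varphi(x')|\le\sqrt{a/R}\,\sqrt{H|x-x'|}$, and $a/R$ is small. By Young's inequality,
\[
\|e^\varphi\nabla D\|_{L^2}\le C_2H\|e^\varphi D\|_{L^2}+CH ,
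\]
where $C_2$ depends only on $\chi$. On $[0,t]$, the function $y=\|e^\varphi D\|_{L^2}$ satisfies
\[
\dot y\le\frac{2\Gamma}R\|e^\varphi\nabla D\|_{L^2}+C\big(\|z_k\|_{L^\infty}^2+\|z_{k-1}\|_{L^\infty}^2\big)y .
\]
Moreover $y(0)\le1$, because $\varphi=0$ on the support of $D(0)$. With $C_1=8C_2$, Gronwall's lemma gives $y(t)\lesssim e^{\Gamma/4}$. As $\varphi\ge\Gamma/2$ for $|x|\le2$, we obtain $\|D(t)\|_{L^2(|x|\le2)}\lesssim e^{-\Gamma/4}$, which is the claim.
\end{proof}

\section{Backwards uniform estimates}\label{s3}

Let $j_n=\lfloor(0.99)^2n\rfloor$, so that $\lam_{j_n}\simeq\lam_n^{0.99}$. When $m=0$, we make the additional assumption
\begin{equation}\label{hyp}
t_k\ge\Big(\frac{30}{c_1}\Big)^2\,\frac nk\;t_{n-1}\qquad\text{for all large $k$ and all $n$ with $j_n\ge k$.}
\end{equation}
No such assumption is made when $m=2400$. Let $T=t_{n_0-1}\le1$.

Given parameters $(\gamma_k,\ell_k)$, let $p_k$ be equal to $p_k^-$ before $S_k$, to the function $p$ of Lemma~\ref{cross} on $S_k$, and to $p_k^+$ after $S_k$. On $I_n$ we decompose a solution $u$ as
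\begin{equation}\label{dec}
u=\psi+Z,\qquad Z=z_{j_n}+Y,\qquad Y=\sum_{k>j_n}p_k .
\end{equation}
The parameters $(\gamma_k,\ell_k)$ will be read off from $\psi(t_k)$, which does not depend on them. When $t$ increases through $t_n$, either $j_n=j_{n+1}$ and $\psi$ is continuous, or $j_n=j_{n+1}-1$ and $\psi$ jumps by $d_{j_{n+1}}(t_n)$.

\begin{proposition}[Uniform backwards estimates]\label{unif}
If $n_0$ is large, there is a sequence $\varrho_n\to0$ with the following property. For each $n_1>n_0$, there exist parameters $(\zeta_k,\gamma_k,\ell_k)_{n_0\le k\le n_1}$ and a Schwartz solution $u$ of \eqref{nls} on $[t_{n_1},T]$ such that, for $n_0\le n\le n_1$, $t\in I_n$ and some $\gamma=\gamma(t)$,
\[
\|\psi-e^{i\gamma}W_{\lam(t)}\|_{L^2}+\lam(t)\|\nabla(\psi-e^{i\gamma}W_{\lam(t)})\|_{L^2}\le\varrho_n,\qquad \|x\psi\|_{L^2}\lesssim\lam(t).
\]
\end{proposition}

On $I_n$ we use the norms
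\[
\|g\|_{W^q}=\|g\|_{L^q}+\lam_n\|\nabla g\|_{L^q},\qquad
\|g\|_{X^q}=\|g\|_{W^q}+\frac{b_n}{\lam_n}\|xg\|_{L^q},\qquad X=X^2 .
\]
Their ratios for the indices $n$ and $n+1$ tend to $1$.

\subsection{Control of the radiation}
Let $Z'=Z-p_n$ on $S_n$, and $Z'=Z$ on $I_n\setminus S_n$.

\begin{lemma}\label{rad}
On $I_n$ we have, for some constant $C$,
\begin{gather}
\|z_{j_n}\|_{W^\infty}+\|Z\|_{W^4}\lesssim1,\qquad \sup_{S_n}\|Z'\|_{L^\infty}\lesssim1,\label{r1}\\
\int_{I_n}\big(\|Y\|_{X^\infty}^2+b_n^{-1}\|Y\|_{X^\infty}\big)dt\lesssim\lam_n^{1/4},\label{r2}\\
|Z'|+\lam_n|\nabla Z'|\lesssim\lam_n^{10}(1+|x|/\lam_n)^C.\label{r3}
\end{gather}
These bounds persist if some of the terms $z_{j_n}$, $p_k$ are omitted. The jump $d$ of $\psi$ at $t_n$ satisfies \eqref{r3} and $\|d\|_X\lesssim b_n\lam_n^{1/10}$.
\end{lemma}

\begin{proof}
\step1{Norms} For $t\in I_n$ and any $k$, monotonicity and convexity give $\lam_n\le\lam_k+\dot\lam(t)|t-t_k|$. Since $|t-t_k|\le\lam_k\rho_k$, we have
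\begin{equation}\label{width}
\lam_n\lesssim\lam_k\Big(1+\frac{b_n}{\lam_n}\rho_k\Big)\lesssim\rho_k .
\end{equation}
With \eqref{pulse}, this yields
\begin{equation}\label{pq}
\|p_k\|_{X^q}\lesssim\e_kN_k\,\rho_k^{2/q}\Big(\frac1{\rho_k}+\frac{b_n}{\lam_n}\Big).
\end{equation}
As $\lam_k\le\rho_k\lesssim\lam_k^{-1}$, we get $\|p_k\|_{X^4}\lesssim\e_kN_k\lam_k^{-1/2}$, which is summable.

If $k\le j_n$, or if $t\in S_n$ and $k\neq n$, then $|t-\tau_k|\gtrsim|I_k|$. In these cases $\rho_k\gtrsim k^{-1/2}$ and $\|p_k\|_{X^\infty}\lesssim\e_kN_k\sqrt k$, which is summable too. Together with \eqref{dinf} and $\lam_n\kappa_k\le1$ for $k\le j_n$, this proves \eqref{r1}.

Let $j=j_n$. The sequence $\e_kN_k\lam_k^{-1/2}$ decreases, so $\sum_{k\ge j}\e_kN_k\lesssim\sqrt j\,\e_jN_j$. Also $b_j\le b_n(\lam_j/\lam_n)^2\lesssim b_n\lam_n^{-0.02}$. By \eqref{pq} and \eqref{eps},
\begin{align*}
\int_{I_n}\|Y\|_{X^\infty}dt&\lesssim\sum_{k>j}\e_kN_k(\lam_k\sqrt k+\lam_n)\lesssim j\,\e_jN_j\lam_j\lesssim b_n\lam_n^{1/4},\\
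\int_{I_n}\|Y\|_{X^\infty}^2dt&\lesssim\Big(\sum_{k>j}\e_kN_k\Big)^2\lesssim\lam_n .
\end{align*}
This is \eqref{r2}. In the same way, \eqref{dk} and \eqref{flat} with $k=j_{n+1}$ give $\|d\|_{W^2}\lesssim b_n\lam_n^{1/4}$ and $\|xd\|_{L^2}\lesssim\lam_n^{11/10}$.

\step2{Smallness near the bubble} Outside the interior of $S_k$, the centers in \eqref{pulse} are at distance at least $3N_k\rho_k$ from the origin. By \eqref{width}, for every $L$,
\[
|p_k|+\lam_n|\nabla p_k|\lesssim_L\lam_k^{-3}N_k^{-L}(1+|x|/\lam_n)^L .
\]
Taking $L\ge20/\theta$ and summing over $k>j_n$ gives the bound \eqref{r3} for the pulses. It remains to treat $z=z_{j_n}$.

If $m=2400$, then $z$ vanishes at the origin to order $m$, and $\|\nabla^mz\|_{L^\infty}\lesssim\kappa_{j_n}^{m+2}$. Since $\lam_n\kappa_{j_n}\le\lam_n^{1/200}$, Taylor's formula gives
\[
|z|+\lam_n|\nabla z|\lesssim\lam_n^{m/200-2}(1+|x|/\lam_n)^m,\qquad m/200-2=10 .
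\]
If $m=0$, then \eqref{flat} and \eqref{hyp} give $\|z_k-z_{k-1}\|_{L^2(|x|\le2)}\lesssim\lam_n^{30}$ for $k\le j_n$. Interpolating with the $H^5$ bound, we get $\|z_k-z_{k-1}\|_{C^1(|x|\le1)}\lesssim\lam_n^{12}$. Summing over $k$ proves the claim for $|x|\le1$. For $|x|\ge1$ it follows from \eqref{r1}.

Finally, $d=z_{j_{n+1}}-z_{j_n}-p_{j_{n+1}}$ when it is nonzero, and each of these terms satisfies \eqref{r3}.
\end{proof}

\subsection{Energy functional}
For $t\in I_n$ and an invariant $\psi\in\Sigma$, write $\lam=\lam(t)$ and set
\[
v(y)=\lam\,e^{-i\lam\dot\lam|y|^2/4}\psi(\lam y),\qquad
\cH_n(t,\psi)=E(v)+\frac{b_n^2}8\|yv\|_{L^2}^2,\qquad \mu=M(W)-M(\psi).
\]
With $c_0=\frac14\|yW\|_{L^2}^2$, define
\[
\cL_n=b_n^{-2}\cH_n-c_0,\qquad \cM_n=b_n^{-2}\mu-c_0 .
\]
Let $h=\lam^2$. Expanding $v$ and using \eqref{scale}, we find
\begin{equation}\label{H}
\cH_n=h\,E(\psi)-\frac{\dot h}4\im\int(x\cdot\nabla\psi)\bar\psi+\frac{\ddot h}{16}\|x\psi\|_{L^2}^2,\qquad \dddot h=0 .
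\end{equation}
By the virial identities, $\cH_n$ is conserved on $I_n$ along the flow of \eqref{nls}.

We call $\psi$ \emph{close} if $\|\psi-e^{i\gamma'}W_{\ell'\lam}\|_X\le b_n^{1/2}$ for some $\gamma'$ and some $\ell'$ with $|\ell'-1|\le\frac14$. In that case $v$ is $H^1$ close to $e^{i\gamma'}W_{\ell'}$. The implicit function theorem gives unique nearby parameters $e^{i\gamma}$ and $\ell\in[\frac12,2]$, continuous in $\psi$, such that
\begin{equation}\label{mod}
v=e^{i\gamma}(W+\eta)_\ell,\qquad \la\eta,iW\ra=\la\eta,|y|^2W\ra=0,\qquad \|\eta\|_{H^1}\ll1 .
\end{equation}

\begin{lemma}[Properties of the functional]\label{ener}
{\rm(i)} If $\psi$ is close and $|\cM_n|\le c_0$, then
\begin{gather}
E(v)\ge\frac\mu{2\ell^2}-Cb_n^4,\label{low}\\
|\ell-1|^2+b_n^{-2}\|\eta\|_{H^1}^2+\|y\eta\|_{L^2}^2\lesssim\max(\cL_n,0)+|\cM_n|+b_n^2.\label{ctl}
\end{gather}
{\rm(ii)} If $\|\psi-e^{i\gamma}W_{\ell\lam}\|_X\lesssim b_n$ for some $\gamma$ and some $\ell\in[\frac12,2]$, then the differentials with respect to $\psi$ satisfy
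\begin{equation}\label{diff}
\Big|D\cH_n(t,\psi)[g]+\frac1{2\ell^2}DM(\psi)[g]\Big|\lesssim b_n\|g\|_X .
\end{equation}
\end{lemma}

\begin{proof}
(i) The profile $W$ is a critical point of $E+\frac12M$, and $2\la\eta,W\ra=-\mu-\|\eta\|_{L^2}^2$. By Lemma~\ref{coer},
\[
\ell^2E(v)=E(W+\eta)=\frac\mu2+\frac12B(\eta)+O(\|\eta\|_{H^1}^3)\ge\frac\mu2+c\|\eta\|_{H^1}^2-Cb_n^4 .
\]
This gives \eqref{low}. By \eqref{mod}, $\|yv\|_{L^2}^2=\ell^2(4c_0+\|y\eta\|_{L^2}^2)$. Hence
\[
\cL_n\ge\frac{c_0}2(\ell-\ell^{-1})^2+\frac c{\ell^2b_n^2}\|\eta\|_{H^1}^2+\frac{\ell^2}8\|y\eta\|_{L^2}^2-2|\cM_n|-Cb_n^2,
\]
which gives \eqref{ctl}.

(ii) Rescale by $\lam$, and write $\psi=P+w$ with $P=e^{i\gamma}W_\ell$. Then $\|w\|_{H^1}\lesssim b_n$ and $\|y\psi\|_{L^2}\lesssim1$. We have $DE(P)[g]=-\ell^{-2}\la P,g\ra$, and $DE$ is locally Lipschitz on $H^1$. The last two terms of \eqref{H} have coefficients $O(b_n)$ and $O(b_n^2)$ in these variables. Their differentials are therefore bounded by a constant times
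\[
b_n\big(\|y\psi\|_{L^2}\|\nabla g\|_{L^2}+\|y\cdot\nabla P\|_{L^2}\|g\|_{L^2}+\|\nabla w\|_{L^2}\|yg\|_{L^2}\big)+b_n^2\|y\psi\|_{L^2}\|yg\|_{L^2}.
\]
This is $O(b_n\|g\|_X)$.
\end{proof}

By \eqref{ctl}, there are fixed constants $\delta_0$ and $C_0$ such that, if $\psi$ is close, $\cL_n\le\delta_0$ and $|\cM_n|\le\delta_0$, then the parameters in \eqref{mod} satisfy
\begin{equation}\label{BS}
|\ell-1|\le\ell_0,\qquad \|\psi-e^{i\gamma}W_{\ell\lam(t)}\|_X\le C_0b_n .
\end{equation}
This is our bootstrap bound. We take $C_0$ large enough that \eqref{BS} also holds at $t=t_n$ when the three hypotheses hold with the index $n+1$.

\subsection{Control of one time step}
Divide $I_n$ into \emph{steps}: first the window $S_n$, then \emph{ordinary} steps of length between $\lam_n^2$ and $2\lam_n^2$. For a step $S$, let
\[
e(S)=\int_S\big(1+\|Y\|_{X^\infty}^2+b_n^{-1}\|Y\|_{X^\infty}\big)dt+\lam_n^{1/4}\mathbf 1_{S=S_n}.
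\]
By \eqref{r2},
\begin{equation}\label{sum}
e(S)\lesssim\lam_n^{1/4},\qquad \sum_{S\subset I_n}e(S)\lesssim|I_n|+\lam_n^{1/4}.
\end{equation}
We write $[\,\cdot\,]_S$ for the increment of a quantity over $S$.

\begin{lemma}[One step]\label{one}
Let $S=[t',t'']\subset I_n$ be a step, and assume that $\psi(t')$ is invariant, Schwartz, and satisfies \eqref{BS}. If $S=S_n$, take $(\gamma_n,\ell_n)=(\gamma,\ell)$. Let $P$ be the solitary wave with $P(t')=e^{i\gamma}W_{\ell\lam(t')}$. Then $u$ exists on $S$, and
\begin{equation}\label{o1}
\sup_S\|\psi-P\|_X\lesssim b_n,\qquad [\cH_n]_S=\frac{[\mu]_S}{2\ell^2}+O(b_n^2e(S)).
\end{equation}
If $S$ is ordinary, then $[\mu]_S=O(b_n^2e(S))$. For the window,
\begin{equation}\label{o2}
[\mu]_{S_n}=4Kb_n^2\im\big(\bar\zeta_n\,\cI(\gamma,\ell)\big)+O(b_n^2\lam_n^\theta).
\end{equation}
\end{lemma}

\begin{proof}
We write $b,\e,N$ for $b_n,\e_n,N_n$, and we set $z=z_{j_n}$ and $w=\psi-P$.

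\step1{The source term} We have
\[
i\pa_t\psi+\Delta\psi+f(\psi)+F=0,\qquad F=f(P+w+Z)-f(P+w)-f(z)+(i\pa_t+\Delta)Y .
\]
Assume, as a bootstrap hypothesis on an initial part of $S$, that
\[
\mathcal N:=\|w\|_{L^\infty_tX}+\|w\|_{L^2_tL^\infty_x}\le C_3b .
\]
Expand $F$ into trilinear terms, ignoring complex conjugation. On an ordinary step, $(i\pa_t+\Delta)Y=0$. On $S_n$, this term cancels the products $PPp_n$, up to the error in Lemma~\ref{cross}(iii). The remaining terms are of four types.
\begin{itemize}
\item[(a)] Terms containing both $P$ and $Z'$. By \eqref{r3}, $\|PZ'\|_{X^\infty}+\|PZ'\|_{X^4}\lesssim\lam_n^9$. The third factor is bounded in $X$ or in $W^4$. So these terms are $O(\lam_n^9)$ in $X$.
\item[(b)] The terms $wZZ$ and $wwZ$. Their $X$ norm is $\lesssim\|w\|_X(\|Z\|_{W^\infty}^2+\|w\|_{L^\infty}^2)$.
\item[(c)] The terms $YZZ$. Their $X$ norm is $\lesssim\|Y\|_{X^\infty}\|Z\|_{W^4}^2\lesssim\|Y\|_{X^\infty}$.
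\item[(d)] On $S_n$ only, the terms $Pp_np_n$ and $Pp_nw$, and the error just mentioned. Their $L^1_tX$ norm is $\lesssim N\e(\e+\mathcal N)+\lam_n^{10}\lesssim b\lam_n^{1/4}$, by \eqref{eps}.
\end{itemize}
Since $b^2\lesssim\lam_n^2\le|S|$, we obtain from \eqref{r1}
\begin{equation}\label{F}
\int\|F\|_X\,dt\lesssim_{C_3}b\,e(S).
\end{equation}

\step2{Closing the bootstrap} Rescale by $\lam_n$, so that $S$ has length at most $2$. Then
\[
(i\pa_s+\Delta)w=-\big(f(P+w)-f(P)\big)-F,\qquad \|f(P+w)-f(P)\|_X\lesssim(1+\|w\|_{L^\infty}^2)\|w\|_X .
\]
We apply the Strichartz estimates to $w$ and $\nabla w$, and we use $W^{1,4}\subset L^\infty$. For the weight we use
\[
\frac d{ds}\|yw\|_{L^2}\le2\|\nabla w\|_{L^2}+\|y(i\pa_s+\Delta)w\|_{L^2}.
\]
Gronwall's lemma gives $\mathcal N\le C(b+\mathcal N^3+\|F\|_{L^1X})$, with $C$ independent of $C_3$. By \eqref{F} and \eqref{sum}, the bootstrap closes for $C_3=2C$ and $n_0$ large. In particular $u$ stays bounded in $H^1$, so it exists on $S$.

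\step3{Energy and mass} The flow of \eqref{nls} conserves $\cH_n$ and $M$. Therefore
\[
\frac d{dt}\cH_n=D\cH_n[iF],\qquad \frac d{dt}M(\psi)=2\la\psi,iF\ra .
\]
On $S$ the scale of $P$ is $(\ell+O(b))\lam(t)$. Hence \eqref{diff} and \eqref{F} give \eqref{o1}.

On an ordinary step, every term of $F$ contains a factor $Z'$. By \eqref{r3},
\[
|\la P,iF\ra|\lesssim\|PZ'\|_{L^2}\big(\|\psi\|_{L^4}^2+\|Z\|_{L^4}^2\big)\lesssim\lam_n^9 ,
\]
where $Z'$ stands for any of its pieces. Also $|\la w,iF\ra|\lesssim b\|F\|_X$. Since $\lam_n^4\lesssim b^2$, we get $[\mu]_S=O(b^2e(S))$.

\step4{The mass in the window} We use the variables and the notation of Lemma~\ref{cross}, with $p=p_n$. Let $\Phi=\psi+p=u-Z'$. Then
\[
(i\pa_s+\Delta)\Phi+f(\Phi)+G=0,\qquad G=f(\Phi+Z')-f(\Phi)-f(z).
\]
Every term of $G$ is of type (a), (b) or (c), and contains a factor $Z'$. As in step 3,
\[
\int_{-1}^1\big(|\la P,iG\ra|+|\la w,iG\ra|\big)ds\lesssim b^2\lam_n^{1/4}.
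\]
In these variables $\|Z'\|_{L^\infty}\lesssim\lam_n$ by \eqref{r1}, and $p,\tilde p$ are $O(\e)$ in $L^1\cap L^\infty$. So by \eqref{eps} and \eqref{bl},
\begin{equation}\label{pG}
\int(|p|+|\tilde p|)|G|\,dy\lesssim\lam_n^9+\e\lam_n(b^2+\e^2+\lam_n^2)\lesssim b^2\lam_n^{1/4}.
\end{equation}
It follows that $[M(\Phi)]_{S_n}=O(b^2\lam_n^{1/4})$.

Now let $g=w+p=\Phi-P$ and
\[
\Theta(s)=\la i(2g-p),\tilde p\ra .
\]
At $s=\pm1$ we have $\tilde p=ip$, so $\Theta=2\la w,p\ra+M(p)$. At these times $\la P,p\ra=O(\lam_n^{10})$ by \eqref{pulse}. Thus
\begin{equation}\label{split}
M(\psi)=M(\Phi)-\Theta+O(\lam_n^{10})\qquad\text{at }s=\pm1 .
\end{equation}
The function $g$ solves $(i\pa_s+\Delta+\cV)g=-\mathcal Q(g)-f(g)-G$. The operator $\Delta+\cV$ is symmetric for $\la\cdot,\cdot\ra$. By Lemma~\ref{cross}(iii),
\[
\frac{d\Theta}{ds}=-2\la\mathcal Q(g)+f(g)+G,\tilde p\ra+O(\lam_n^{10}).
\]
Since $\|w\|_{H^1}\lesssim b$,
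\[
|\la\mathcal Q(g)-\mathcal Q(p)+f(g),\tilde p\ra|\lesssim\e(\e b+b^2+\e^3)\lesssim b^2\lam_n^{1/4}.
\]
With \eqref{pG} and \eqref{split}, we obtain
\[
[\mu]_{S_n}=-2\int_{-1}^1\la\mathcal Q(p),\tilde p\ra\,ds+O(b^2\lam_n^{1/4}).
\]
Lemma~\ref{cross}(iv) now gives \eqref{o2}.
\end{proof}

\subsection{End of the proof of Proposition~\ref{unif}}
Let $\beta_n=|I_n|+\lam_n^\theta$, so that $\sum_n\beta_n<\infty$. Let $\zeta=(\zeta_k)_{n_0\le k\le n_1}$ range over the closed unit polydisc. We define $u$ by its value $u(t_{n_1})=\psi+Z$, where $\psi$ corresponds to
\[
v=\big(1-c_0b_{n_1+1}^2/M(W)\big)^{1/2}\,W .
\]
Since $\|\nabla W\|_{L^2}^2=M(W)$, at this time $\cM_{n_1+1}=0$ and $\cL_{n_1+1}=O(b_{n_1}^2)$.

\step1{Induction} We claim that, if each $\zeta_n$ takes the value $\hat\zeta_n$ defined below, then at the end of every step of $I_n$ the function $\psi$ is close and
\begin{equation}\label{ind}
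|\cM_n|\le C\beta_n,\qquad \cL_n\le C'\sum_{k\ge n}\beta_k .
\end{equation}
For $n_0$ large these bounds imply \eqref{BS}. The constants in Lemma~\ref{one} depend only on \eqref{BS}, and not on $C$ or $C'$.

Assume that the claim holds up to the end of $I_{n+1}$. By Lemma~\ref{rad} and \eqref{diff}, the jump at $t_n$ changes $\mu$ and $\cH_{n+1}$ by $O(b_n^2\lam_n^{1/10})$. After the jump $\psi$ is still close, and it satisfies \eqref{BS}. Let $\gamma$, $\ell$ and $\mu^-$ be its parameters and its mass deficit, so that
\[
\mu^-=b_{n+1}^2\big(c_0+O(\beta_{n+1})\big).
\]
For $n=n_1$ this holds by the choice of the data. Define $\hat\zeta_n$ by
\begin{equation}\label{feed}
4K\,\overline{\hat\zeta_n}\;\cI(\gamma,\ell)=i\big(c_0-\mu^-/b_n^2\big).
\end{equation}
Since $b_{n+1}/b_n\to1$ and $|\cI|\gtrsim1$, we have $|\hat\zeta_n|\le1$. If $\zeta_n=\hat\zeta_n$, then \eqref{o2} shows that the deficit at the end of $S_n$ is
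\[
\mu^+=b_n^2\big(c_0+O(\lam_n^\theta)\big).
\]

We now follow $\cL$. At $t_n$ we change the index, which does not affect $v$. Since $b_n\ge b_{n+1}$, the lower bound \eqref{low} gives
\[
\cL_n-\cL_{n+1}=(b_n^{-2}-b_{n+1}^{-2})E(v)\le(b_n^{-2}-b_{n+1}^{-2})\frac{\mu^-}{2\ell^2}+O(b_n^2).
\]
By \eqref{o1}, the window adds $(\mu^+-\mu^-)/(2\ell^2b_n^2)+O(\lam_n^{1/4})$. The total increase is at most
\[
\frac1{2\ell^2}\Big(\frac{\mu^+}{b_n^2}-\frac{\mu^-}{b_{n+1}^2}\Big)+O(\lam_n^{1/10})=O(\beta_n+\beta_{n+1}).
\]
At the end of the window, $\psi$ is close by \eqref{o1}, so \eqref{BS} holds again.

We then apply Lemma~\ref{one} to the ordinary steps one after the other. Each step keeps $\psi$ close and changes $\cL_n$ and $\cM_n$ by $O(e(S))$. By \eqref{sum}, these changes add up to $O(\beta_n)$. This proves \eqref{ind}, provided that $C$, then $C'$, then $n_0$ are chosen large.

\step2{Choice of the parameters} Each $\hat\zeta_n$ depends on all the $\zeta_k$, so we use a fixed point argument. Let $D_{n_1}$ be the closed polydisc, and define successively
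\[
D_{n-1}=\{\zeta\in D_n:\ \zeta_n=\hat\zeta_n(\zeta)\}.
\]
By step 1, $\hat\zeta_n$ is defined on $D_n$ and takes values in the closed unit disc. It is continuous there, because the flow, the decomposition \eqref{mod} and the functions of Lemma~\ref{cross} are continuous. Thus every $D_n$ is closed.

By Tietze's theorem, we extend each $\hat\zeta_n$ to a continuous map from the polydisc to the closed unit disc. By Brouwer's theorem, the map $(\hat\zeta_n)_n$ has a fixed point. By descending induction, this point lies in every $D_n$.

For this choice of $\zeta$, \eqref{ind} holds on all of $[t_{n_1},T]$. By \eqref{ctl}, the parameter $\ell$ of each step of $I_n$ tends to $1$ as $n\to\infty$, uniformly in $n_1$. The proposition now follows from the first estimate in \eqref{o1}.\qed

\section{Compactness arguments}\label{s4}

\subsection{Passing to the limit}

\begin{proposition}\label{lim}
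Let $\omega$ be admissible with exponent $\nu$, let $\lam$ be given by \eqref{ode}, and let $\delta>0$. Assume either that $m=2400$, or that $m=0$ and \eqref{hyp} holds. Then there exist $T>0$, a solution $U\in C([1/T,+\infty),H^1)$ of \eqref{nls} and $u^*\in L^2$ with $\|u^*\|_{L^2}\le\delta$, such that $u=\mathcal CU$ satisfies
\[
u(t)=e^{i\gamma(t)}W_{\lam(t)}+r(t),\qquad r(t)\to u^*\ \text{ in }L^2,\qquad \|Jr(t)\|_{L^2}=o\big(t/\lam(t)\big)
\]
as $t\downarrow0$, for some function $\gamma$. If $\nu>2$, then $u$ and $U$ are continuous with values in $\Sigma$, and $\|\nabla r(t)\|_{L^2}=o(1/\lam(t))$.
\end{proposition}

\begin{proof}
\step1{Uniform bounds} Take $n_0$ so large that $\sum_{k\ge n_0}\|p_k^*\|_{L^2}\le\delta$ for every choice of the $\zeta_k$. Let $u_{n_1}=\psi+Z$ be given by Proposition~\ref{unif}, and let $u^*_{n_1}=\sum_kp_k^*$. By \eqref{small}, \eqref{pulse} and \eqref{eps}, uniformly in $n_1$,
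\[
\|Z\|_{H^{1/2}}\lesssim\sum_k\e_k\kappa_k^{1/2}\lesssim1,\qquad \|JZ\|_{L^2}\lesssim\sum_k\e_kR_k\lesssim1 .
\]
Here we used that $\|Jp\|_{L^2}$ is constant for a free wave $p$. If $\nu>2$, then by \eqref{bl} and the choice of $\theta$,
\[
\|\nabla Z\|_{L^2}\lesssim\sum_k\e_k\kappa_k\lesssim\sum_k\lam_k^{\frac13-\frac2{3\nu}-2\theta}\lesssim1 .
\]
The $H^{1/2}$ bound and Duhamel's formula give $\|z_k(t)-z_k(0)\|_{L^2}\lesssim t^{1/4}$. Hence on $I_n$
\[
\|Z(t)-u_{n_1}^*\|_{L^2}\lesssim t^{1/4}+\sum_{k>j_n}\e_k .
\]
Finally, Proposition~\ref{unif} gives $\|J(\psi-e^{i\gamma}W_\lam)\|_{L^2}\lesssim\lam+\varrho_nt/\lam$, and we recall that $t/\lam(t)\to\infty$.

\step2{The limit} The functions $e^{-iT\Delta}u_{n_1}(T)$ are bounded in $H^{1/2}$ and in $L^2(|x|^2dx)$. So $u_{n_1}(T)$ converges in $L^2$ along a subsequence. By a diagonal extraction, we may assume that each $\zeta_k$ converges too. Then $u_{n_1}^*\to u^*$ in $L^2$, with $\|u^*\|_{L^2}\le\delta$.

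The solutions $\mathcal Cu_{n_1}$ are bounded in $H^1$ on every compact subinterval of $[1/T,+\infty)$, and they converge in $L^2$ at time $1/T$. Hence they converge in $C_{\rm loc}([1/T,+\infty),L^2)$ to an $H^1$ solution $U$. For each fixed $t$, we extract a limit of the phases and use weak lower semicontinuity. The bounds of step 1 and of Proposition~\ref{unif} then pass to $u=\mathcal CU$.

If $\nu>2$, then $u(T)\in\Sigma$ and $u$ is locally bounded in $H^1$ on $(0,T]$. So $u$, and hence $U$, is continuous with values in $\Sigma$.
\end{proof}

In the setting of Proposition~\ref{lim}, $\|u\|_{L^2}=\|U\|_{L^2}\le\|W\|_{L^2}+\delta$. Let $\tilde\lam(t)=t\lam(1/t)$. The transform \eqref{pc} sends $W_\lam$ to $e^{i|x|^2/4t}\,\overline W_{\tilde\lam}$, and the quadratic phase changes this function by $O(\lam(1/t))$ in $\dot H^1$. Therefore
\begin{equation}\label{U}
\tilde\lam(t)\big\|\nabla\big(U(t)-e^{-i\gamma(1/t)}\overline W_{\tilde\lam(t)}\big)\big\|_{L^2}\to0\quad\text{as }t\to+\infty .
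\end{equation}
In the three results, the global solution is a time translate of $U$, and the finite time solution is $v(t)=\bar u(-t)$. It remains to choose $\omega$.

\subsection{Proof of Theorem~\ref{th1} and Corollary~\ref{cor}}
We take $m=0$.

\smallskip
\noindent\emph{Power rates.} For $\nu>1$, let $\omega(l)=\sqrt{\nu(\nu-1)}\,l^{-1/\nu}$. By \eqref{ode}, $\dot\lam=(1+o(1))\nu\lam^{1-1/\nu}$. Hence
\[
\lam(t)=(1+o(1))t^\nu,\qquad \tilde\lam(t)=(1+o(1))t^{1-\nu}.
\]
For $k\le j_n$ we have $t_k/t_{n-1}\gtrsim e^{\sqrt n/(100\nu)}$, so \eqref{hyp} holds. Proposition~\ref{lim} and \eqref{U} give the first part of Theorem~\ref{th1} with $\nu=1+\alpha$. For $\nu>2$ they give the first part of Corollary~\ref{cor}.

\smallskip
\noindent\emph{Stretched exponential rates.} Let $\omega(l)=\alpha|\log l|^{1+1/\alpha}$, which is admissible with exponent $4$. Now $\dot\lam=(1+o(1))\lam\omega(\lam)$. Hence
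\[
|\log\lam(t)|=(1+o(1))t^{-\alpha},\qquad t_n=(1+o(1))n^{-1/(2\alpha)}.
\]
If $k$ is large and $k\le j_n$, then $n/k>1.02$ and $t_k/t_{n-1}\ge\frac12(n/k)^{1/(2\alpha)}$. Thus \eqref{hyp} holds as soon as
\[
1.02^{\frac1{2\alpha}-1}\ge2(30/c_1)^2 .
\]
Since $c_1$ depends only on $\chi$, this defines $\alpha_*$. Proposition~\ref{lim} and \eqref{U} give the remaining statements.\qed

\subsection{Proof of Theorem~\ref{th3}}
We take $m=2400$, $\delta=1$ and $M_*=(\|W\|_{L^2}+1)^2$. Given $g$, let
\[
L_j=4+\log\big(8^jg(4^j)\big),\qquad \frac1{\omega(l)}=\sum_{j\ge1}\frac{2^{-j}}{L_j}\,l^{1/L_j}.
\]
Since $L_j\ge4$, the function $\omega$ is admissible with exponent $4$, and
\[
t\simeq\int_0^{\lam(t)}\frac{dl}{l\omega(l)}=\sum_j2^{-j}\lam(t)^{1/L_j}.
\]
So there is $c>0$ such that $t<c2^{-j}$ implies $\lam(t)<e^{-L_j}$. If $c2^{-j-1}\le t<c2^{-j}$ and $j$ is large, then $t\ge4^{-j}$, and
\[
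\frac1{\lam(t)}\ge\frac t{\lam(t)}\ge4^{-j}e^{L_j}\ge2^jg(4^j)\ge2^jg(1/t).
\]
Hence $\lam(t)g(1/t)\to0$ as $t\downarrow0$, and $\tilde\lam(t)g(t)\to0$ as $t\to+\infty$. Proposition~\ref{lim} and \eqref{U} give the two lower bounds. Since $g$ is nondecreasing, the bound for $U$ survives the time translation to $[0,+\infty)$.\qed

\begin{thebibliography}{99}
\bibitem{BW} J. Bourgain and W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, Ann. Scuola Norm. Sup. Pisa 25 (1997).
\bibitem{CDS} R. Carles, E. Dumas and C. Sparber, Geometric optics and instability for NLS and Davey--Stewartson models, arXiv:1006.4701.
\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. 181 (2010).
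\bibitem{Do} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015).
\bibitem{Fan} C. Fan, Log--log blow up solutions blow up at exactly $m$ points, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).
\bibitem{JLR} J. Jendrej, A. Lawrie and C. Rodriguez, Dynamics of bubbling wave maps with prescribed radiation, arXiv:1908.08512.
\bibitem{KS} J. Krieger and W. Schlag, Non-generic blow-up solutions for the critical focusing NLS in 1-D, J. Eur. Math. Soc. 11 (2009).
\bibitem{KK} B. Kwak and S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation, arXiv:2602.21968.
\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\RR^n$, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{LY} Y. Lan and X. Yuan, Construction of two-bubble blow-up solutions for the mass-critical gKdV equations, arXiv:2602.17457.
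\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el, Blow up for the critical gKdV equation III: exotic regimes, Ann. Sc. Norm. Super. Pisa 14 (2015).
\bibitem{MR} Y. Martel and P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical NLS, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018); arXiv:1512.00900.
\bibitem{Me90} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. 129 (1990).
\bibitem{Me93} F. Merle, Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power, Duke Math. J. 69 (1993).
\bibitem{MeRa05} F. Merle and P. Rapha\"el, The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation, Ann. of Math. 161 (2005).
\bibitem{MeRa06} F. Merle and P. Rapha\"el, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation, J. Amer. Math. Soc. 19 (2006).
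\bibitem{Mi} T. Mizumachi, Vortex solitons for 2D focusing nonlinear Schr\"odinger equation, Differential Integral Equations 18 (2005).
\bibitem{Pe} G. Perelman, On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation, Ann. Henri Poincar\'e 2 (2001).
\bibitem{Ra} P. Rapha\"el, Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation, Math. Ann. 331 (2005).
\bibitem{RS} P. Rapha\"el and J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. 24 (2011).
\bibitem{SW} N. Shioji and K. Watanabe, Uniqueness and nondegeneracy of positive radial solutions of $\operatorname{div}(\rho\nabla u)+\rho(-gu+hu^p)=0$, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem{SZ} G. Simpson and I. Zwiers, Vortex collapse for the $L^2$-critical nonlinear Schr\"odinger equation, arXiv:1010.5864.
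\bibitem{We} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983).
\bibitem{Zh} Y. Zhao, Construction of strongly interacting two-bubble blow-up solutions for the mass-critical fractional Schr\"odinger equations, arXiv:2612.03095.
\end{thebibliography}
\end{document}
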